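\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[top=35truemm,bottom=35truemm,left=30truemm,right=30truemm]{geometry}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\Tr}{\mathrm{Trans}}
\newcommand{\ep}{\varepsilon}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\iv}[1]{\langle #1 \rangle}
\newcommand{\into}{\hookrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{A Casselman criterion for local $A$-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

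\begin{document}
\maketitle

\begin{abstract}
We characterize the local $A$-packets of good parity of $p$-adic split odd special orthogonal groups and symplectic groups by Jacquet modules.
An irreducible representation with the right infinitesimal parameter lies in $\Pi_\psi$ if and only if its exponents satisfy an explicit finite system of inequalities.
For tempered $\psi$, this is Casselman's criterion.
It follows that membership in such a packet, and hence unitarity in the good parity case, depends only on the $L$-parameters of the representation and of its Aubert dual.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $F$ be a $p$-adic field, and let $G_n$ be either the split group $\SO_{2n+1}(F)$ or $\Sp_{2n}(F)$.
An $A$-parameter for $G_n$ can be viewed as a self-dual representation
\[
\psi = \bigoplus_\rho \bigoplus_{i \in I_\rho} \rho \boxtimes S_{a_i} \boxtimes S_{b_i}
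\]
of $W_F \times \SL_2(\C) \times \SL_2(\C)$.
It determines a product $\tau_\psi$ of Speh representations of a general linear group.
Arthur \cite{Ar} attached to $\psi$ a finite collection $\Pi_\psi$ of irreducible unitary representations of $G_n$, the \emph{local $A$-packet}, by comparing characters of $G_n$ with the twisted character of $\tau_\psi$.
These packets supply the local components of the discrete automorphic spectrum.
However, as Atobe stresses in \cite{At1}, the definition does not reveal their local meaning: it does not say which property of $\pi$ itself places $\pi$ in $\Pi_\psi$.
\vskip 10pt

For tempered $\psi$, such a property is known.
A representation lies in $\Pi_\psi$ if and only if it has the same infinitesimal parameter as $\psi$ and its exponents satisfy Casselman's inequalities.
The purpose of this paper is to prove a criterion of the same kind for non-tempered $\psi$.
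We assume that $\psi$ is \emph{of good parity}, i.e., that each irreducible summand of $\psi$ is self-dual of the same type as $\psi$.
By a theorem of M{\oe}glin, every other packet is obtained from one of these by an irreducible parabolic induction (see \cite[Proposition 8.11]{X2}).
\vskip 10pt

We recall what is known.
M{\oe}glin \cite{Moe06, Moe09a, Moe11} constructed the members of $\Pi_\psi$ recursively (see also Xu \cite{X2}), and Atobe \cite{At1} made this construction computable.
Building on it, Atobe \cite{At2} and Hazeltine--Liu--Lo \cite{HLL} gave algorithms which find all packets containing a given representation.
On the Galois side, $\Pi_\psi$ has been identified with a microlocal packet \cite{CHL}, and Ciubotaru--Okada \cite{CO} characterized the stable distributions attached to microlocal packets by a rigidity property.
\par

There are also simple \emph{necessary} conditions for $\pi \in \Pi_\psi$.
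M{\oe}glin and Xu found constraints on the Jacquet modules of $\pi$ (\cite[Proposition 8.3]{X2}).
Hazeltine--Liu--Lo--Zhang \cite{HLLZ} proved that $\phi_\pi \geq \phi_\psi$ in the closure ordering of $L$-parameters.
The same then holds for the Aubert dual $\hat\pi$ and the parameter $\hat\psi$ in which the two copies of $\SL_2(\C)$ are interchanged.
For general linear groups, these two closure relations are sufficient (Lo \cite{Lo}).
For $G_n$ they are not, as Example \ref{ex.closure} shows.
\vskip 10pt

To state our criterion, set
\[
A_i = \frac{a_i+b_i}{2}-1, \quad B_i = \frac{a_i-b_i}{2}.
\]
We call $(A_i,B_i)$ a \emph{block} of $\psi$.

\begin{defi}\label{def}
Let $\rho$ be a self-dual irreducible supercuspidal representation of $\GL_d(F)$, and let $\pi$ be a representation of finite length of $G_n$ or of a general linear group.
\begin{enumerate}
\item
A sequence $(x_1, \dots, x_k)$ of real numbers is a \emph{$\rho$-word} of $\pi$ if a Jacquet module of $\pi$ along a standard parabolic subgroup has a subquotient $\rho|\cdot|^{x_1} \boxtimes \dots \boxtimes \rho|\cdot|^{x_k} \boxtimes \pi_0$ with $\pi_0 \neq 0$.
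The $x_j$ are its \emph{letters}.

\item
For $x - e \in \Z$, let $\iv{x,e}$ be the set of $z \in x+\Z$ lying between $x$ and $e$, ends included.
We call $(x,e)$ a \emph{test pair} if $-e \notin \iv{x,e}$, i.e., if $|x| < |e|$ or $x = e \neq 0$.

\item
For a test pair $(x,e)$, let $m_{\pi,\rho}(x,e)$ be the largest number of letters $e$ in a $\rho$-word of $\pi$ all of whose letters lie in $\iv{x,e}$.
Set
\[
N_{\psi,\rho}(x,e) = \#\{ i \in I_\rho \mid B_i \in \iv{x,e},\ A_i \geq |e| \}.
\]
\end{enumerate}
\end{defi}

We write $\lambda_\pi$ and $\lambda_\psi$ for the infinitesimal parameters (\S \ref{s.inf}).
The following is our main result.

\begin{thm}\label{main}
Let $\psi$ be an $A$-parameter for $G_n$ of good parity, and let $\pi$ be an irreducible representation of $G_n$.
Then the following are equivalent.
\begin{enumerate}
\item[(a)] $\pi \in \Pi_\psi$.
\item[(b)] $\lambda_\pi = \lambda_\psi$, and for each $\rho$, every $\rho$-word of $\pi$ is a $\rho$-word of $\tau_\psi$.
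\item[(c)] $\lambda_\pi = \lambda_\psi$, and $m_{\pi,\rho}(x,e) \leq N_{\psi,\rho}(x,e)$ for each $\rho$ and each test pair $(x,e)$.
\end{enumerate}
\end{thm}

No unitarity is assumed in (b) or (c).
Since $\lambda_\pi$ can be read from the cuspidal support and the cuspidal reducibility points, condition (c) describes $\Pi_\psi$ without endoscopy and without any recursion.
When $\psi$ is tempered, $N_{\psi,\rho}(x,e) = 0$ for $e < 0$, and the inequalities with $e<0$ are Casselman's criterion.
The inequalities with $x = e$ are the necessary condition \cite[Proposition 8.3 (ii)]{X2}.
The implication (a) $\Rightarrow$ (b) follows quickly from known properties of endoscopic transfer.
The substance of the theorem is (c) $\Rightarrow$ (a).
\vskip 10pt

The criterion can be expressed by $L$-parameters.
Let $\tau_\phi$ be the irreducible representation of a general linear group with $L$-parameter $\phi$.
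For $L$-parameters $\phi, \phi'$ of $G_n$, write $\phi \succeq \phi'$ if they have the same infinitesimal parameter and
\[
m_{\tau_\phi,\rho}(x,e) \leq m_{\tau_{\phi'},\rho}(x,e)
\]
for each $\rho$ and each test pair with $e < 0$.
With this relation in place of the closure ordering, the statement known for general linear groups becomes true for $G_n$.

\begin{thm}\label{mainL}
For $\psi$ of good parity,
\[
\Pi_\psi = \{ \pi \in \Irr(G_n) \mid \phi_\pi \succeq \phi_\psi,\ \phi_{\hat\pi} \succeq \phi_{\hat\psi} \}.
\]
\end{thm}

Atobe and M{\'i}nguez \cite{AM2} proved that an irreducible representation of good parity is unitary if and only if it lies in some $A$-packet.
Combining this with our theorems, we find that unitarity is controlled by the size of Jacquet modules.

\begin{cor}\label{unitary}
Let $\pi$ be an irreducible representation of $G_n$ of good parity.
\begin{enumerate}
\item $\pi$ is unitary if and only if Theorem \ref{main} (c) holds for some $\psi$ of good parity.
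\item Whether $\pi$ is unitary depends only on the pair $(\phi_\pi, \phi_{\hat\pi})$.
\item Suppose that $\pi$ is unitary. If $\pi' \in \Irr(G_n)$ satisfies $\lambda_{\pi'} = \lambda_\pi$, and for each $\rho$, every $\rho$-word of $\pi'$ is a $\rho$-word of $\pi$, then $\pi'$ is unitary.
\end{enumerate}
\end{cor}

Let us indicate the proof of (c) $\Rightarrow$ (a).
In \cite{At1}, following M{\oe}glin, the packet $\Pi_\psi$ is obtained by taking derivatives from a packet whose blocks are positive and far apart.
We run this process backwards, in the order of blocks introduced in \cite{At1}, starting from an arbitrary $\pi$ which satisfies (c).
Each step shifts a block and replaces $\pi$ with the socle of an induced representation.
The main point is that the inequalities survive this step (Proposition \ref{shift}).
Once the blocks are far apart, the inequalities determine the shape of the Langlands data.
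One inequality can be lost when two equal blocks are separated, and we treat this case by induction.
\vskip 10pt

In \S \ref{s.pre}, we collect the results that we quote.
Section \ref{s.words} develops properties of words and proves the necessity of the criterion.
We study the shift of a block in \S \ref{s.shift}, and finish the proof of Theorem \ref{main} in \S \ref{s.proof}.
Theorem \ref{mainL}, Corollary \ref{unitary} and two examples are the subject of \S \ref{s.cons}.
Like the works cited above, this paper relies on Arthur's classification; see \cite{AGIKMS} for its status.
\vskip 10pt

\noindent
\textbf{Notation.}
All representations are smooth and of finite length.
Normalized parabolic induction is written $\tau_1 \times \tau_2$ or $\tau \rtimes \pi$, and $\tau^k = \tau \times \dots \times \tau$.
We identify supercuspidal representations of $\GL_d(F)$ with irreducible representations of $W_F$.
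Usually one self-dual $\rho$ is fixed.
We then write $[x] = \rho|\cdot|^x$, drop $\rho$ from the notation, and say ``word'' for ``$\rho$-word''.
A \emph{word in $I$} is a word with all letters in the set $I$.
An irreducible representation of a general linear group is \emph{supported in $I$} if its cuspidal support consists of $[x]$ with $x \in I$.

\section{Preliminaries}\label{s.pre}

\subsection{Langlands classification}\label{s.GL}
For $x-y \in \Z$, the unique irreducible subrepresentation of $[x] \times \dots \times [y]$ is denoted by $\Delta[x,y]$ when the exponents decrease by steps of $1$, and by $Z[x,y]$ when they increase by steps of $1$.
We call $x$ the \emph{top} of $\Delta[x,y]$.
We use the following results of Zelevinsky \cite{Z} freely.
\begin{itemize}
\item
A product of $\Delta$'s (or of $Z$'s) with pairwise unlinked segments is irreducible and independent of the order.
In particular, $[z]$ commutes with $\Delta[x,y]$ unless $z \in \{x+1,y-1\}$.
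\item
An irreducible $\tau$ supported in a coset of $\Z$ can be written as $\tau = L(\mm)$ for a unique multi-set $\mm = \{\Delta[x_j,y_j]\}$.
It embeds in the product of these $\Delta[x_j,y_j]$, arranged either by increasing $x_j$ or by increasing $y_j$.
\item
Such a $\tau$ also embeds in a product of $Z[x'_j,y'_j]$'s arranged by decreasing $y'_j$.
\end{itemize}
Every $\pi \in \Irr(G_n)$ is of the form $L(\mm;\pi_t) = \soc(L(\mm) \rtimes \pi_t)$, where $\pi_t$ is tempered and $\mm$ consists of essentially discrete series representations with negative exponents.
\par

Consider a shifted Speh representation
\[
v = L(\Delta[x,y], \Delta[x+1,y+1], \dots, \Delta[x+r,y+r]).
\]
By \cite{KL}, its words are obtained by reading Young subdiagrams of a rectangle.
We need the following consequences, and their analogues for Jacquet modules taken from the right.
\begin{enumerate}
\item[(S1)] A non-empty word of $v$ begins with $x$ and is in $\iv{y,x+r}$. Its largest letter and its smallest letter each occur once.
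\item[(S2)] Both $(x,x-1,\dots,y)$ and $(x,x+1,\dots,x+r)$ are words of $v$. The words in $\iv{x,x+r}$ are the initial parts of the latter, and removing it leaves $L(\Delta[x-1,y], \dots, \Delta[x+r-1,y+r])$.
\end{enumerate}
Put $u(A,B) = L(\Delta[B,-A], \dots, \Delta[A,-B])$.
Then $\tau_\psi$ is the irreducible product of the $u(A_i,B_i)$ over all $\rho$ and $i \in I_\rho$.

\subsection{Derivatives and socles}
Let $D_x(\pi)$ be the coefficient of $[x]$ in the semisimplified Jacquet module of $\pi$.
For $w = (x_1,\dots,x_k)$, put $D_w = D_{x_k} \circ \dots \circ D_{x_1}$, so that $w$ is a word of $\pi$ if and only if $D_w(\pi) \neq 0$.
Let $\ep_x(\pi)$ be the largest $k$ with $D_x^k(\pi) \neq 0$.
Thus $\ep_x(\pi) = m_\pi(x,x)$ for $x \neq 0$.

\begin{thm}[{\cite[\S 3]{AM1}}]\label{der}
Let $x \neq 0$ and $\pi \in \Irr(G_n)$.
Then $S_x^k(\pi) = \soc([x]^k \rtimes \pi)$ is irreducible.
Counted with multiplicity, it is the only irreducible subquotient of $[x]^k \rtimes \pi$ with $\ep_x = \ep_x(\pi)+k$.
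Moreover, if $k = \ep_x(\pi)$, then $D_x^k(\pi)$ is a multiple of an irreducible $\pi_0$, and $\pi = S_x^k(\pi_0)$.
\end{thm}

For $\tau = L(\mm)$, let $t_\tau(x)$ be the number of elements of $\mm$ with top $x$.
The next lemma is part of the matching formula for general linear groups (\cite{J}, \cite{Mi}; see \cite[Theorem 5.11]{LM}).

\begin{lem}\label{GLmatch}
We have $\ep_x(\tau) \geq t_\tau(x) - t_\tau(x-1)$.
If $\ep_x(\tau) = 0$, then $[x]^k \times \tau$ has a unique irreducible subquotient $\tau'$ with $\ep_x(\tau') = k$, and
\[
t_{\tau'}(x-1) = \max\{ t_\tau(x-1) - k,\ t_\tau(x) \}.
\]
\end{lem}

\subsection{Infinitesimal parameters}\label{s.inf}
For $w \in W_F$, put $d_w = \mathrm{diag}(|w|^{1/2}, |w|^{-1/2})$.
Define $\lambda_\pi(w) = \phi_\pi(w,d_w)$, $\phi_\psi(w,g) = \psi(w,g,d_w)$ and $\lambda_\psi(w) = \psi(w,d_w,d_w)$.
For a real number $z$, we also write $\lambda_\pi(z)$ and $\lambda_\psi(z)$ for the multiplicity of $[z]$.

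\begin{prop}[M{\oe}glin; see \cite{Moe09b}, \cite{X1}]\label{inf}
\begin{enumerate}
\item If $\sigma \in \Irr(G_n)$ is supercuspidal, there is a unique $\alpha \geq 0$ such that $[\alpha] \rtimes \sigma$ is reducible. We have $\lambda_\sigma(z) = \max\{\alpha-|z|,0\}$ for $z \in \alpha+\Z$, and $\lambda_\sigma(z)=0$ for other $z$.
\item If $\tau$ and $\pi_0$ are irreducible and $\pi$ is an irreducible subquotient of $\tau \rtimes \pi_0$, then $\lambda_\pi = \lambda_\tau \oplus \lambda_{\pi_0} \oplus \lambda_\tau^\vee$.
\item If $\pi \in \Pi_\psi$, then $\lambda_\pi = \lambda_\psi$.
\end{enumerate}
\end{prop}

From now on, all $A$-parameters are of good parity.
For a fixed $\rho$, the numbers $A_i$ and $B_i$ lie in a single coset of $\Z$ in $(1/2)\Z$.
If $\lambda_\pi = \lambda_\psi$, so do the letters of all words of $\pi$, and we only consider numbers in this coset.
Note that $A_i \geq |B_i|$.
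Put
\[
\nu_\psi(z) = \#\{ i \in I_\rho \mid B_i = z \}, \qquad
\kappa_\pi(x) = \lambda_\pi(x-1) + \lambda_\pi(x+1) - 2\lambda_\pi(x).
\]
The Clebsch--Gordan formula gives
\begin{equation}\label{tops}
\lambda_\psi(z) - \lambda_\psi(z+1) = \#\{ i \mid |B_i| \leq z \leq A_i \} \qquad (z \geq 0).
\end{equation}
Hence, when $\lambda_\pi = \lambda_\psi$,
\begin{equation}\label{kappa}
\kappa_\pi(x) = \#\{ i \mid A_i = x-1 \} - \nu_\psi(x) - \nu_\psi(-x) \qquad (x \geq 1).
\end{equation}

\subsection{$A$-packets}
We use three facts about $A$-packets.

\begin{enumerate}
\item[(A1)] (\cite[Proposition 2.4.3]{Ar})
If $\psi$ is obtained from $\psi_0$ by adding two copies of the block $(A,B)$, then $\Pi_\psi$ consists of the irreducible summands of the unitary representations $u(A,B) \rtimes \pi_0$ with $\pi_0 \in \Pi_{\psi_0}$.

\item[(A2)] (\cite{Moe09a}; see \cite[\S 7]{X2}, \cite[\S 3.2]{At1})
Suppose that for each $\rho$, we have $B_i \geq 0$ and the sets $\iv{B_i,A_i}$ are pairwise disjoint.
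Then $\Pi_\psi$ consists of the representations $L(\mm;\pi(\phi,\eta))$ such that, for some integers $0 \leq l_i \leq b_i/2$,
\[
\mm = \bigcup_{\rho,i} \{ \Delta_\rho[B_i+j,-A_i+j] \mid 0 \leq j < l_i \}, \qquad
\phi = \bigoplus_{\rho,i}\ \bigoplus_{B_i+l_i \leq z \leq A_i-l_i} \rho \boxtimes S_{2z+1},
\]
and the character $\eta$ of the component group alternates with $z$ in each inner sum.

\item[(A3)] (\cite[Theorem 2.2.1]{Ar}, \cite[\S 6]{X1})
Write $\psi = \psi_+ \oplus \psi_-$, where $\psi_+$ (resp.~$\psi_-$) collects the summands with $b_i$ odd (resp.~even).
The endoscopic character identity for the element $s_\psi = \psi(1,1,-1)$ reads
\[
\sum_{\pi \in \Pi_\psi} \pi = \Tr(\Theta_{\psi_+} \otimes \Theta_{\psi_-}).
\]
Here $\Theta_{\psi_\pm}$ is the stable character whose twisted transfer is the twisted character of $\tau_{\psi_\pm}$.
(For even orthogonal groups, one works modulo the outer automorphism.)
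We have $D_x \circ \Tr = \Tr \circ (D_x \otimes 1 + 1 \otimes D_x)$.
The twisted transfer is injective on stable characters, and it takes $D_x$ to the Jacquet functor which removes $[x]$ on the left and $[-x]$ on the right.
\end{enumerate}

The point of (A3) is that all coefficients on the left-hand side are positive.

\section{Words}\label{s.words}

\subsection{Basic properties}
If an irreducible representation embeds in an induced representation, then each inducing factor can be replaced with a suitable irreducible subquotient.
We do this without comment.
A word of $\tau$ is \emph{complete} if it exhausts the cuspidal support of $\tau$.

\begin{lem}\label{basic}
Let $\pi$, $\pi_0$ and $\tau$ be irreducible.
\begin{enumerate}
\item If $(x_1,\dots,x_k)$ is a word of $\pi$, then $\pi \into [x_1] \times \dots \times [x_k] \rtimes \pi_1$ for some irreducible $\pi_1$.
\item If $\pi \into \tau \rtimes \pi_0$, then every word of $\tau$ is a word of $\pi$. So is a complete word of $\tau$ followed by a word of $\pi_0$.
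\item The words of $\tau_1 \times \tau_2$ are the shuffles of words of $\tau_1$ and $\tau_2$. Every word of $\tau \rtimes \pi_0$ is a shuffle of a word $w_1$ of $\tau$, a word $w_2$ of $\tau^\vee$, and a word of $\pi_0$. The letters of $w_1$ and the negatives of the letters of $w_2$ together form a sub-multi-set of the support of $\tau$.
\item Given $\pi$ and a set $I$, there is an embedding $\pi \into \tau_1 \rtimes \pi_1$ with irreducible factors such that $\tau_1$ is supported in $I$ and no word of $\pi_1$ begins in $I$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertion (1) is \cite[Lemma 5.3]{X1}, (2) is Frobenius reciprocity, and (3) follows from the geometric lemma and Tadi{\'c}'s formula \cite{T}.
For (4), apply (1) to a longest word in $I$.
\end{proof}

We refer to (3) as the \emph{shuffle rule}.
Note that $\Delta[x,y]^\vee = \Delta[-y,-x]$ and $Z[x,y]^\vee = Z[-y,-x]$.

\begin{lem}\label{segments}
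Let $\pi$ be irreducible, let $(x,e)$ be a test pair, and put $m = m_\pi(x,e)$.
Then $\pi \into u_1 \times \dots \times u_m \rtimes \pi_0$, where $u_j = \Delta[x_j,e]$ if $e<0$, and $u_j = Z[x_j,e]$ if $e>0$, with $x_j \in \iv{x,e}$.
For each $z$, at most $\ep_z(\pi)$ of the $x_j$ are equal to $z$.
In particular,
\begin{equation}\label{step}
m_\pi(x,e) \leq m_\pi(x-1,e) + \ep_x(\pi) \qquad (e<0,\ e < x).
\end{equation}
\end{lem}
\begin{proof}
We have $\pi \into \tau \rtimes \pi_1$, where $\tau$ is irreducible, is supported in $\iv{x,e}$, and contains $[e]$ exactly $m$ times.
If $e<0$, embed $\tau$ in a product of $\Delta$'s with increasing lower ends.
If $e>0$, embed it in a product of $Z$'s with decreasing upper ends.
The first $m$ factors are the $u_j$.
Their product is irreducible, so every shuffle of their words is a word of $\pi$.
This gives the remaining assertions.
\end{proof}

\begin{lem}\label{socle}
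Let $(x,e)$ be a test pair and $J = \iv{x,e}$.
Let $u$ be $\Delta[z,e]$ or $Z[z,e]$ with $z \in J$.
Suppose that $\pi$ is irreducible and that no word of $\pi$ begins in $J$.
Then, counted with multiplicity, exactly one irreducible subquotient of $u^k \rtimes \pi$ has a word in $J$ with $k$ letters $e$.
It is the socle.
The same holds for $u^k \times \pi$ when $\pi$ is a representation of a general linear group.
\end{lem}
\begin{proof}
Non-empty words of $u^\vee$ begin with $-e \notin J$.
By Tadi{\'c}'s formula, $u^k \boxtimes \pi$ is therefore the only term of a Jacquet module whose first factor is supported in $J$ and contains $[e]$ exactly $k$ times.
Every irreducible subrepresentation has this term by Frobenius reciprocity.
\end{proof}

\subsection{Necessity}
\begin{prop}\label{nec}
In Theorem \ref{main}, we have (a) $\Rightarrow$ (b) $\Rightarrow$ (c).
Moreover, $m_{\tau_\psi}(x,e) = N_\psi(x,e)$ for every test pair.
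\end{prop}
\begin{proof}
Let $w$ be a word of $\pi \in \Pi_\psi$.
By positivity in (A3), $D_w \Tr(\Theta_{\psi_+} \otimes \Theta_{\psi_-}) \neq 0$.
Hence $w$ is a shuffle of $w_+$ and $w_-$ with $D_{w_\pm}(\Theta_{\psi_\pm}) \neq 0$.
Taking twisted transfers, we see that $w_\pm$ is a word of $\tau_{\psi_\pm}$.
So $w$ is a word of $\tau_\psi = \tau_{\psi_+} \times \tau_{\psi_-}$.
With Proposition \ref{inf} (3), this proves (b).
\par

By (S1) and (S2), $m_{u(A,B)}(x,e)$ equals $1$ if $B \in \iv{x,e}$ and $A \geq |e|$, and equals $0$ otherwise.
The shuffle rule gives the last assertion, and hence (b) $\Rightarrow$ (c).
\end{proof}

We say that $\pi$ is \emph{$\psi$-bounded} if it satisfies Theorem \ref{main} (c).

\subsection{Words and reducibility}
The next lemma is modeled on the invariant $\mathfrak{d}$ of Kang--Kashiwara--Kim--Oh \cite{KKKO}.
An irreducibility criterion for $[x] \rtimes \pi$ in terms of Langlands data can be found in \cite[\S 7]{AM1}.

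\begin{lem}\label{jump}
Let $x \geq 1$ and $\pi \in \Irr(G_n)$.
Then
\[
\ep_x(\pi) + \ep_{-x}(\pi) + \kappa_\pi(x) \geq 0,
\]
with equality if $[x] \rtimes \pi$ is irreducible.
\end{lem}
\begin{proof}
Let $M(s,\pi) \colon [s] \rtimes \pi \to [-s] \rtimes \pi$ be the standard intertwining operator, and write $M(-s,\pi)M(s,\pi) = \mu(s,\pi)^{-1}$.
The function $\mu$ is a product of rank one factors determined by the cuspidal support of $\pi$ (see \cite{W}).
On the real axis, the factor for $[s] \times [z]$ has a double zero at $s=z$, simple poles at $s = z \pm 1$, and no other zeros or poles.
For $s>0$, the factor for a supercuspidal $\sigma$ has no zero, and its only pole is a simple one at the reducibility point (\cite{Si}).
By Proposition \ref{inf}, $\mu(s,\pi)^{-1}$ has order $\kappa_\pi(x)$ at $s = x$.
\par

We claim that for $y = \pm x$, the operator $M(s,\pi)$ has a pole of order exactly $k = \ep_y(\pi)$ at $s = -y$.
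Write $\pi \into [y]^k \rtimes \pi_0$ with $\ep_y(\pi_0) = 0$.
Then $M(s,\pi)$ is the restriction of the composition
\[
[s] \times [y]^k \rtimes \pi_0 \to [y]^k \times [s] \rtimes \pi_0 \to [y]^k \times [-s] \rtimes \pi_0 \to [-s] \times [y]^k \rtimes \pi_0.
\]
At $s=-y$, the first map is holomorphic and bijective since $|2y| \geq 2$.
The third map has a pole of order $k$ with bijective leading term, since $[y] \times [y]$ is irreducible.
The second map is induced from $M(s,\pi_0)$.
As $\ep_y(\pi_0)=0$, only the open cell contributes to the $[y]$-part of the Jacquet module of $[-y] \rtimes \pi_0$.
Hence $M(s,\pi_0)$ is holomorphic at $s=-y$, where it corresponds to the projection onto this part.
In particular, its kernel $V$ satisfies $D_y(V) = 0$.
\par

So the leading term of the composition has kernel isomorphic to $[y]^k \rtimes V$, on which $D_y^{k+1}$ vanishes.
But $D_y^{k+1}([-y] \rtimes \pi) \neq 0$.
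The leading term is therefore nonzero on $[-y] \rtimes \pi$, and the claim follows.
\par

By the claim, $(s-x)^{\ep_x(\pi)+\ep_{-x}(\pi)} \mu(s,\pi)^{-1}$ is holomorphic at $s=x$, and its value there is, up to sign, the product of two nonzero operators between $[x] \rtimes \pi$ and $[-x] \rtimes \pi$.
If these representations are irreducible, the value is nonzero.
\end{proof}

\begin{cor}\label{jump2}
If $x \geq 1$ and $\ep_x(\pi) = 0$, then
\[
\ep_{-x}(S_x^k(\pi)) \leq \max\{ \ep_{-x}(\pi),\ k - \kappa_\pi(x) \}.
\]
\end{cor}
\begin{proof}
Put $\pi_j = S_x^j(\pi)$, so that $\ep_x(\pi_j) = j$ and $\kappa_{\pi_j}(x) = \kappa_\pi(x) - 2j$.
Suppose that $\ep_{-x}(\pi_{j+1}) > \ep_{-x}(\pi_j)$.
Since $[x] \rtimes \pi_j$ and $[-x] \rtimes \pi_j$ have the same subquotients, the difference is $1$, and $\pi_{j+1} = S_{-x}^1(\pi_j)$ by Theorem \ref{der}.
Then $\pi_{j+1}$ is a quotient of $[x] \rtimes \pi_j$ by \cite[Lemma 2.2]{AG}.
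It is also the socle and has multiplicity one, so $[x] \rtimes \pi_j$ is irreducible.
Lemma \ref{jump} now gives $\ep_{-x}(\pi_{j+1}) = j+1-\kappa_\pi(x)$.
The corollary follows.
\end{proof}

The pair $(0,0)$ is not a test pair.
The corresponding inequality comes for free.

\begin{cor}\label{zero}
Suppose that $\lambda_\pi = \lambda_\psi$ and that $m_\pi \leq N_\psi$ at $(0,1)$ and $(-1,-1)$.
Then $\ep_0(\pi) \leq \nu_\psi(0)$.
In particular, if $\pi$ is $\psi$-bounded, then $\ep_z(\pi) \leq \nu_\psi(z)$ for all $z$.
\end{cor}
\begin{proof}
We may assume that the coset attached to $\rho$ is $\Z$.
Put $j = \ep_0(\pi)$ and $c = \#\{i \mid A_i = 0\}$, and write $\pi \into [0]^j \rtimes \pi_0$.
By Lemma \ref{basic} (2), \eqref{step} and \eqref{kappa},
\begin{align*}
\ep_1(\pi_0) &\leq m_\pi(0,1) \leq \nu_\psi(1) + \nu_\psi(0) - c, \\
\ep_{-1}(\pi_0) &\leq m_\pi(0,-1) \leq \nu_\psi(-1) + j, \\
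\kappa_{\pi_0}(1) &= c - \nu_\psi(1) - \nu_\psi(-1) - 2j.
\end{align*}
Adding these and using Lemma \ref{jump}, we get $0 \leq \nu_\psi(0) - j$.
\end{proof}

Finally, we describe the effect of a socle on the neighboring letter.

\begin{lem}\label{neighbor}
Let $(x,e)$ be a test pair with $e>0$, and let $\sigma$ be irreducible with $\ep_{e+1}(\sigma) = 0$.
Then $\sigma' = S_{e+1}^k(\sigma)$ satisfies
\[
m_{\sigma'}(x,e) \leq \max\{ m_\sigma(x,e) - k,\ m_\sigma(x,e+1) \}.
\]
\end{lem}
\begin{proof}
Apply Lemma \ref{basic} (4) to $I = \iv{x,e+1}$, and write $\sigma \into \tau \rtimes \sigma_0$.
Then $\ep_{e+1}(\tau)=0$ and $t_\tau(e+1) \leq m_\sigma(x,e+1)$.
Arranging the segments of $\tau$ by increasing tops, we see that $t_\tau(e) \leq m_\sigma(x,e)$.
\par

We have $\sigma' \into \tau' \rtimes \sigma_0$ for an irreducible subquotient $\tau'$ of $[e+1]^k \times \tau$.
Since $-x < e$, neither $e$ nor $e+1$ occurs in the support of $\tau'^\vee$.
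Also, no word of $\sigma_0$ begins in $I$.
By the shuffle rule, $\ep_{e+1}(\tau') = k$ and $m_{\sigma'}(x,e) \leq m_{\tau'}(x,e) \leq t_{\tau'}(e)$.
Now use Lemma \ref{GLmatch}.
\end{proof}

\section{Shifting a block}\label{s.shift}

\subsection{Statement}
Let $\pi$ be $\psi$-bounded.
Fix $\rho$ and a block $(A,B)$ of $\psi$ with multiplicity $K$ such that
\begin{enumerate}
\item[(H1)] no $B_i$ lies in $J = \iv{B+1,A+1}$;
\item[(H2)] if $B_i = B$, then $A_i \geq A$.
\end{enumerate}
We allow $B \leq 0$.
Take $1 \leq k \leq K$.
Let $\psi'$ be obtained from $\psi$ by replacing $k$ copies of $(A,B)$ with $(A+1,B+1)$.
By (H1) and Corollary \ref{zero}, no word of $\pi$ begins in $J$.
Hence, with $Z = Z[B+1,A+1]$, the representation
\[
\pi' = \soc(Z^k \rtimes \pi)
\]
is irreducible by Lemma \ref{socle}.
Proposition \ref{inf} (2) gives $\lambda_{\pi'} = \lambda_{\psi'}$.

\begin{prop}\label{shift}
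If $k = K$, then $\pi'$ is $\psi'$-bounded.
If $k < K$, then all the inequalities $m_{\pi'} \leq N_{\psi'}$ hold, except possibly the one for $\rho$ and the test pair $(B,-A-1)$.
\end{prop}

\begin{prop}\label{descent}
If $\pi' \in \Pi_{\psi'}$, then $\pi \in \Pi_\psi$.
\end{prop}

\subsection{Proof of Proposition \ref{shift}}
For $\rho' \not\cong \rho$, every $\rho'$-word of $\pi'$ is a $\rho'$-word of $\pi$.
So only $\rho$ matters.
Write $N = N_\psi$, $N' = N_{\psi'}$ and $\nu = \nu_\psi$.
\par

For $z \in J$, put $\pi_z = \soc(Z[z,A+1]^k \rtimes \pi)$, and put $\pi_{A+2} = \pi$.
Thus $\pi' = \pi_{B+1}$.
We claim that
\begin{equation}\label{tower}
\pi_{y} \into Z[y,z-1]^k \rtimes \pi_z \qquad (B+1 \leq y < z \leq A+2).
\end{equation}
This is clear for $z = A+2$.
Otherwise, $\pi_y \into Z[y,z-1]^k \rtimes \pi''$ for some irreducible subquotient $\pi''$ of $Z[z,A+1]^k \rtimes \pi$.
The letter $A+1$ occurs neither in $Z[y,z-1]$ nor in its contragredient.
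So $\pi''$ has a word in $J$ with $k$ letters $A+1$, and $\pi'' = \pi_z$ by Lemma \ref{socle}.
The shuffle rule also shows that $\ep_{z-1}(\pi_z) = 0$ when $z-1 \in J$.

\subsubsection*{Step 1: test pairs with $e > 0$}
A non-empty word of $Z^\vee$ begins with $-A-1$.
If it is in $\iv{x,e}$, then $e > A+1$, and it does not contain $e$.
By the shuffle rule,
\[
m_{\pi'}(x,e) \leq m_\pi(x,e) + k\delta, \qquad N'(x,e) = N(x,e) + k\delta - k\delta',
\]
where $\delta = 1$ if $x \leq B+1 \leq e \leq A+1$, $\delta' = 1$ if $x \leq B \leq e \leq A$, and they are zero otherwise.
We may therefore assume that $x \leq B \leq e \leq A$.
We prove
\begin{equation}\label{top}
m_{\pi_{e+1}}(x,e) \leq N(x,e) - k
\end{equation}
by descending induction on $e$.
By \eqref{tower}, $\pi_{e+1} = S_{e+1}^k(\sigma)$ with $\sigma = \pi_{e+2}$.
The shuffle rule gives $m_\sigma(x,e) \leq m_\pi(x,e) \leq N(x,e)$.
If $e = A$, then (H1) gives
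\[
m_\sigma(x,e+1) \leq N(x,A+1) \leq N(x,A) - K.
\]
If $e < A$, the induction hypothesis and (H1) give
\[
m_\sigma(x,e+1) \leq N(x,e+1) - k \leq N(x,e) - k.
\]
In both cases, \eqref{top} follows from Lemma \ref{neighbor}.
\par

If $e = B$, then $\pi' = \pi_{e+1}$ and \eqref{top} is the desired inequality.
If $e > B$, then $\pi' \into Z[B+1,e]^k \rtimes \pi_{e+1}$, so $m_{\pi'}(x,e) \leq N(x,e) = N'(x,e)$.

\subsubsection*{Step 2: test pairs with $e<0$ and $x \neq B$}
A word of $Z$ in $\iv{x,e}$ can contain $e$ only if $e = B+1$.
A word of $Z^\vee$ in $\iv{x,e}$ can contain $e$ only if $e = -A-1$.
Hence
\begin{equation}\label{bottom}
m_{\pi'}(x,e) \leq m_\pi(x,e) \quad \text{if } e \notin \{B+1,-A-1\},
\end{equation}
and $m_{\pi'}(x,e) \leq m_\pi(x,e) + k$ in any case.
This much holds also for $x = B$.
Since $x \neq B$, we have $N'(x,e) \geq N(x,e)$.
Moreover, $N'(x,e) = N(x,e)+k$ if $e = B+1$, or if $e = -A-1$ and $x > B$.
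It remains to treat the case where
\[
e = -A-1, \quad x \leq B-1.
\]
Put $\sigma = \pi_{A+1} = S_{A+1}^k(\pi)$, $m = m_\sigma(x,e)$ and $N_0 = N(x,e)$.
By \eqref{tower} and the shuffle rule, $m_{\pi'}(x,e) \leq m$.
We show that $m \leq N_0$.
\par

Let $I = \iv{x,e} \setminus \{e\}$.
Its elements lie between $-A$ and $A-1$.
Write $\sigma \into \tau \rtimes \sigma_0$ as in Lemma \ref{basic} (4).
The letters $\pm(A+1)$ occur neither in $\tau$ nor in $\tau^\vee$.
By Lemma \ref{segments}, $\sigma$ has a word consisting of letters in $I$ followed by $m$ letters $e$.
Since no word of $\sigma_0$ begins in $I$, the shuffle rule gives
\[
\ep_{-A-1}(\sigma_0) \geq m.
\]
It also gives $\ep_{A+1}(\sigma_0) \geq k$.
Equality holds because $[A+1]$ commutes with $\tau$.
So $\sigma_0 = S_{A+1}^k(\pi_0)$ with $\ep_{A+1}(\pi_0) = 0$, and $\sigma \into [A+1]^k \times \tau \rtimes \pi_0$.
\par

Now $D_{A+1}^k(\sigma)$ is a multiple of $\pi$.
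Hence a complete word of $\tau$ followed by a word of $\pi_0$ is a word of $\pi$.
In particular, $\ep_{-A-1}(\pi_0) \leq N_0$.
Moreover, the multiplicity $c$ of $[-A]$ in the support of $\tau$ satisfies
\[
c \leq \#\{ i \mid B_i \in I,\ A_i \geq A \} = N_0 - \nu(-A-1) + \#\{ i \mid A_i = A,\ B_i \leq x \}.
\]
Here we used the inequality for the test pair $(x,-A)$ when $I \neq \emptyset$.
By \eqref{kappa} and (H1),
\begin{align*}
\kappa_{\pi_0}(A+1) &= \#\{ i \mid A_i = A \} - \nu(-A-1) - c \\
&\geq \#\{ i \mid A_i = A,\ B_i > x \} - N_0 \geq k - N_0.
\end{align*}
Corollary \ref{jump2} now gives $m \leq \ep_{-A-1}(\sigma_0) \leq N_0$.

\subsubsection*{Step 3: the letter $B$}
We show that
\begin{equation}\label{epB}
\ep_B(\pi') \leq \nu(B) - k.
\end{equation}
For $B>0$, this is contained in Step 1.
For $B = 0$, it follows from Corollary \ref{zero} applied to $\pi'$ and $\psi'$, whose hypotheses hold by Steps 1 and 2.
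\par

Suppose that $B<0$.
Put $r = m_\pi(B,A+1)$ and $Y = Z[B,A+1]$.
By (H1) and (H2), $r \leq \nu(B) - K$.
Since no word of $\pi$ begins in $J$, Lemma \ref{segments} gives $\pi \into Y^r \rtimes \sigma_1$.
Write $\sigma_1 \into [B]^j \rtimes \sigma_2$ with $\ep_B(\sigma_2) = 0$.
As $Y^r \times [B]^j$ is irreducible, we have $r + j \leq \ep_B(\pi) \leq \nu(B)$.
By the maximality of $r$, no word of $\sigma_2$ in $J$ contains $A+1$.
Since $Y$ commutes with $Z$,
\[
\pi' \into Y^r \times \tau \rtimes \sigma_2
\]
for some irreducible subquotient $\tau$ of $Z^k \times [B]^j$.
\par

Consider a word of $\pi'$ in $J$ with $k$ letters $A+1$.
None of these letters comes from $\sigma_2$, from $Y$ (whose words begin with $B$), or from $Y^\vee$ or $\tau^\vee$ (which do not contain $[A+1]$).
So $\tau$ has such a word, and this determines $\tau$ by Lemma \ref{socle}.
Let $X = \soc(Z \times [B])$.
The other subquotient of $Z \times [B]$ is $Y$, so $\ep_B(X) = 0$.
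With $l = \min\{j,k\}$, the subquotient $X^l \times Z^{k-l} \times [B]^{j-l}$ of a reordering of $Z^k \times [B]^j$ also has a word in $J$ with $k$ letters $A+1$.
Hence it contains $\tau$, and $\ep_B(\tau) \leq j - l$.
\par

Finally, non-empty words of $Y^\vee$ and $\tau^\vee$ begin with $-A-1$ or $-B$, and both are different from $B$.
Therefore
\[
\ep_B(\pi') \leq r + j - l = \max\{ r,\ r+j-k \} \leq \nu(B) - k.
\]

\subsubsection*{Step 4: test pairs with $e<0$ and $x = B$}
If $e = B$, the inequality is \eqref{epB}.
If $e < -A-1$, it follows from \eqref{bottom}, since $N'(B,e) = N(B,e)$.
Suppose that $-A-1 \leq e < B$.
By \eqref{step}, Step 2 and \eqref{epB},
\[
m_{\pi'}(B,e) \leq N'(B-1,e) + \nu(B) - k.
\]
By (H2), the right-hand side equals $N'(B,e)$ if $e \geq -A$, and also if $e = -A-1$ and $k = K$.
This completes the proof of Proposition \ref{shift}.
\qed

\subsection{Proof of Proposition \ref{descent}}
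Let $w$ be a complete word of $Z^k$.
Then $D_w(\pi')$ contains $\pi$.
We apply $D_w$ to the identity (A3) for $\psi'$.
\par

By (H1) and (S1), the only factors of $\tau_{\psi'}$ with a non-empty word in $J$ are the $k$ copies of $u(A+1,B+1)$.
They belong to the same factor $\tau_{\psi'_\epsilon}$, where $\epsilon \in \{+,-\}$.
By (S2), removing $w$ on the left and its negative on the right turns each of these copies into $u(A,B)$.
So this operation takes $\tau_{\psi'_\epsilon}$ to a multiple of $\tau_{\psi_\epsilon}$, and $D_w(\Theta_{\psi'_\epsilon})$ is a scalar multiple of $\Theta_{\psi_\epsilon}$.
Hence
\[
\sum_{\sigma' \in \Pi_{\psi'}} D_w(\sigma') = c \sum_{\sigma \in \Pi_\psi} \sigma
\]
for some constant $c$.
There is no cancellation on the left-hand side.
Thus $\pi' \in \Pi_{\psi'}$ implies $\pi \in \Pi_\psi$.
\qed

\section{Proof of the criterion}\label{s.proof}

\subsection{Disjoint blocks}
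\begin{lem}\label{ddr}
Let $\psi$ be as in (A2).
Then every $\psi$-bounded $\pi$ belongs to $\Pi_\psi$.
\end{lem}
\begin{proof}
Write $\pi = L(\mm;\pi(\phi,\eta))$ and fix $\rho$.
Let $\Delta[x,-y] \in \mm$, so that $x<y$.
In the standard module, we can put the segments with top at most $x$ in front, and then arrange them by increasing lower ends.
So $\pi$ has a word $(x',x'-1,\dots,-y')$ with $x' \leq x$ and $y' \geq y$.
Hence $N_\psi(x,-y') \geq 1$, and there is $i$ with
\[
0 \leq B_i \leq x < y \leq A_i.
\]
Consider the list consisting of $x$ and $y$ for each $\Delta[x,-y] \in \mm$, together with $z$ for each summand $\rho \boxtimes S_{2z+1}$ of $\phi$.
For $z \geq 0$, the multiplicity of $z$ in this list is $\lambda_\pi(z) - \lambda_\pi(z+1)$.
By \eqref{tops}, the list contains each element of $\bigcup_i \iv{B_i,A_i}$ exactly once, and nothing else.
In particular, $\phi$ is multiplicity-free.
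\par

Fix a block $(A,B)$.
For $B < z \leq A$, we have $\ep_z(\pi) = 0$.
Suppose that $\Delta[x,-y] \in \mm$ with $B < x \leq A$.
Then $\mm$ contains some $\Delta[x-1,-y']$ with $y' > y$, for otherwise $[x]$ could be moved to the front of the standard module.
So the segments inside this block are $\Delta[B+j,-y_j]$ for $0 \leq j < l$, with $y_0 > \dots > y_{l-1} \geq B+l$.
\par

Now let $B+l < z \leq A$ with $\rho \boxtimes S_{2z+1} \subset \phi$.
Since $z-1$ is not a top in $\mm$, the representation $[z]$ commutes with all elements of $\mm$.
Hence $D_z(\pi(\phi,\eta)) = 0$.
By \cite[Lemma 7.3]{X1}, this means that $\phi$ contains $\rho \boxtimes S_{2z-1}$ and that $\eta$ takes opposite values on these two summands.
So the $z$ that occur in $\phi$ form an initial part of $\iv{B+l,A}$, on which $\eta$ alternates.
The remaining elements are the $y_j$, whence $y_j = A-j$.
By (A2), $\pi \in \Pi_\psi$.
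\end{proof}

\subsection{Equal blocks}
Put $b(\psi) = \sum_\rho \sum_{i \in I_\rho} b_i$.
This number is unchanged by the shifts of \S \ref{s.shift}.
We say that $\psi$ is \emph{separated} if for each $\rho$, all $B_i \geq 1$, and any two distinct blocks satisfy $A_i + 3 \leq B_j$ or $A_j + 3 \leq B_i$.
Blocks may occur with multiplicities.

\begin{lem}\label{equal}
Let $\psi$ be separated, and assume Theorem \ref{main} for all parameters with a smaller value of $b$.
Let $\pi$ be $\psi$-bounded, and let $(A,B)$ be a block of multiplicity $K \geq 2$.
Define $\psi'$ and $\pi'$ as in \S \ref{s.shift} with $k=1$.
Then $\pi'$ is $\psi'$-bounded, or $\pi \in \Pi_\psi$.
\end{lem}
\begin{proof}
Suppose that $\pi'$ is not $\psi'$-bounded.
By Proposition \ref{shift}, only the inequality at $(B,-A-1)$ fails.
Since $N_{\psi'}(B-1,-A-1) = 0$, Lemma \ref{segments} gives
\[
\pi' \into \Delta \rtimes \pi_1, \qquad \Delta = \Delta[B,-A-1],
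\]
with $\pi_1$ irreducible.
Let $\psi_0$ be obtained from $\psi$ by removing two copies of $(A,B)$.
Let $\psi_1$ be obtained from $\psi_0$ by adding two copies of $(A,B+1)$, where we understand $\psi_1 = \psi_0$ if $A=B$.
Then $b(\psi_1) = b(\psi) - 2$, and $\lambda_{\pi_1} = \lambda_{\psi_1}$ by \eqref{tops}.
We will show that $\pi_1$ is $\psi_1$-bounded.
For $\rho' \not\cong \rho$, the $\rho'$-words of $\pi_1$ are $\rho'$-words of $\pi'$, so again only $\rho$ matters.
\par

Put $I = \iv{-A-1,A+1}$.
Since $N_\psi(-A,A+1) = N_\psi(A,-A-1) = 0$, no word of $\pi$ in $I$ contains $\pm(A+1)$.
By the shuffle rule, a word of $\pi'$ in $I$ contains at most one such letter.
As $\Delta$ already supplies one,
\begin{equation}\label{star}
\text{no word of $\pi_1$ in $I$ contains $\pm(A+1)$.}
\end{equation}
\par

Next we check that $\ep_z(\pi_1) \leq \nu_{\psi_1}(z)$ for all $z$.
Put $j = \ep_z(\pi_1)$, so that $\pi' \into \Delta \times [z]^j \rtimes \pi_2$ for some $\pi_2$.
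Note that $\ep_z(\pi') \leq \nu_{\psi'}(z)$ for all $z$, by Proposition \ref{shift} and Corollary \ref{zero}.
\begin{itemize}
\item If $z \notin \{B,B+1,-A-2\}$, then $[z]$ commutes with $\Delta$, so $j \leq \nu_{\psi'}(z) = \nu_{\psi_1}(z)$.
\item If $z = B$, the same argument gives $j + 1 \leq \nu_{\psi'}(B) = K-1$.
\item If $z = -A-2$, then $j=0$, since $N_{\psi'}(B,-A-2) = 0$.
\item If $z = B+1$ and $A = B$, then $j=0$ by \eqref{star}.
\item If $z = B+1$ and $A > B$, then every irreducible subquotient of $\Delta \times [z]^j$ has $\ep_z \geq j-1$ by Lemma \ref{GLmatch}. So $j \leq \nu_{\psi'}(B+1) + 1 = 2$.
\end{itemize}
In each case, $j \leq \nu_{\psi_1}(z)$.
\par

Blocks of $\psi_1$ with the same $B_i$ have the same $A_i$.
By Lemma \ref{segments}, it therefore remains to exclude an embedding $\pi_1 \into u \rtimes \pi_2$, where $u$ is $\Delta[B_i,-A_i-1]$ or $Z[B_i,A_i+1]$ for a block $(A_i,B_i)$ of $\psi_1$.
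If $B_i \in \{B,B+1\}$, it is excluded by \eqref{star}.
Otherwise, since $\psi$ is separated, either every letter of $u$ commutes with $\Delta$, or $u = \Delta[B_i,-A_i-1]$ has a segment containing that of $\Delta$.
In both cases, the complete word of $u$ is a word of $\pi'$.
This contradicts $N_{\psi'}(B_i,\pm(A_i+1)) = 0$.
Thus $\pi_1$ is $\psi_1$-bounded.
\par

By our assumption, $\pi_1 \in \Pi_{\psi_1}$.
By (A1), $\pi_1 \into u(A,B+1) \rtimes \pi_0$ for some $\pi_0 \in \Pi_{\psi_0}$, where $u(A,A+1)$ is understood to be absent.
So $\pi' \into v \rtimes \pi_0$ for an irreducible subquotient $v$ of $\Delta \times u(A,B+1)$.
\par

The word $(B,B-1,\dots,-A-1)$ of $\pi'$ takes its last letter from $v$.
Indeed, $v^\vee$ does not contain $[-A-1]$, and $m_{\pi_0}(B,-A-1) = 0$ by Proposition \ref{nec}.
By Lemma \ref{socle}, $v$ is the socle of $\Delta \times u(A,B+1)$, i.e.,
\[
v = L(\Delta[B,-A-1], \Delta[B+1,-A], \dots, \Delta[A,-B-1]).
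\]
Now let $w = (B+1,\dots,A+1)$.
No word of $v$ or of $\pi_0$ begins with a letter of $w$.
By Tadi{\'c}'s formula and (S2) for $v^\vee$, we obtain $D_w(v \rtimes \pi_0) = u(A,B) \rtimes \pi_0$.
Since $D_w(\pi')$ contains $\pi$, we conclude from (A1) that $\pi \in \Pi_\psi$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{nec}, it suffices to show that a $\psi$-bounded $\pi$ lies in $\Pi_\psi$.
We use induction on $b(\psi)$.
By Proposition \ref{descent}, we may replace $(\psi,\pi)$ with $(\psi',\pi')$ whenever $\pi'$ is $\psi'$-bounded.
\par

For each $\rho$, list the distinct blocks as $(A_1,B_1), \dots, (A_r,B_r)$, with $B_j$ increasing, and with $A_j$ decreasing among blocks with the same $B_j$.
Take integers $0 \ll t_1 \ll \dots \ll t_r$.
Shift all copies of the last block together $t_r$ times, then all copies of the previous block $t_{r-1}$ times, and so on.
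Conditions (H1) and (H2) hold at each step, and $k=K$.
By Proposition \ref{shift}, we may thus assume that $\psi$ is separated, with gaps between distinct blocks as large as we wish.
\par

Now let $(A,B)$ be a block of multiplicity $K \geq 2$, and put $b = A-B+1$.
Shift one copy once.
By Lemma \ref{equal}, either we are done, or the result is bounded.
In the latter case, the shifted block has multiplicity one, and no other block has the same $B_i$.
By Proposition \ref{shift}, we can continue until it has been shifted $(K-1)(b+2)$ times.
The resulting parameter is separated, and $(A,B)$ now has multiplicity $K-1$.
Repeating this, we reach a separated parameter without multiplicities.
Then Lemma \ref{ddr} applies.
\qed

\section{Consequences}\label{s.cons}

\subsection{$L$-parameters and unitarity}
\begin{lem}\label{Lpar}
For $\pi \in \Irr(G_n)$ and a test pair $(x,e)$ with $e<0$, we have $m_\pi(x,e) = m_{\tau_{\phi_\pi}}(x,e)$.
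\end{lem}
\begin{proof}
Write $\pi = L(\mm;\pi_t)$, and let $\tau_t$ be the tempered representation of a general linear group with the same $L$-parameter as $\pi_t$.
Then
\[
\pi \into L(\mm) \rtimes \pi_t, \qquad \tau_{\phi_\pi} \into L(\mm) \times \tau_t \times L(\mm)^\vee.
\]
By Lemma \ref{segments} and Casselman's criterion, $m_{\pi_t}(x,e) = 0$.
The same vanishing holds for $\tau_t$ and $L(\mm)^\vee$, because any of their segments which contains $e$ has top at least $|e| > x$.
By Lemma \ref{basic} (2) and (3), both sides are equal to $m_{L(\mm)}(x,e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainL}]
We have $\tau_{\phi_\psi} = \tau_\psi$.
By Lemma \ref{Lpar} and Proposition \ref{nec}, the relation $\phi_\pi \succeq \phi_\psi$ says that $\lambda_\pi = \lambda_\psi$ and that the inequalities in Theorem \ref{main} (c) hold for $e<0$.
The words of $\hat\pi$ are the negatives of those of $\pi$ (\cite[Th\'eor\`eme 1.7]{Au}), and the blocks of $\hat\psi$ are the $(A_i,-B_i)$.
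Also, $\lambda_{\hat\pi} = \lambda_\pi$ and $\lambda_{\hat\psi} = \lambda_\psi$.
Hence $\phi_{\hat\pi} \succeq \phi_{\hat\psi}$ gives exactly the inequalities for $e>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unitary}]
By \cite[Theorem 1.1]{AM2}, $\pi$ is unitary if and only if $\pi \in \Pi_\psi$ for some $\psi$.
This $\psi$ is of good parity since $\lambda_\psi = \lambda_\pi$.
So (1) and (2) follow from Theorems \ref{main} and \ref{mainL}.
In (3), Theorem \ref{main} (b) shows that $\pi'$ lies in every packet which contains $\pi$.
\end{proof}

\subsection{Examples}
Here $\rho$ is the trivial character of $\GL_1(F)$.
As in \cite{At1}, we write $\pi(x_1^{\eta_1}, \dots, x_r^{\eta_r})$ for the tempered representation with parameter $S_{2x_1+1} \oplus \dots \oplus S_{2x_r+1}$ and signs $\eta_j$.

\begin{ex}
The representation $[1/2] \times [1/2] \rtimes \mathbf{1}$ of $\SO_5(F)$ has four irreducible subquotients:
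\begin{align*}
\pi_1 &= \pi((1/2)^+,(1/2)^+), & \pi_2 &= \pi((1/2)^-,(1/2)^-), \\
\pi_3 &= L([-1/2];\pi((1/2)^+)), & \pi_4 &= L([-1/2],[-1/2];\mathbf{1}).
\end{align*}
Their invariants $(\ep_{1/2},\ep_{-1/2})$ are $(2,0)$, $(1,0)$, $(0,1)$ and $(0,2)$.
For the three parameters
\[
(S_2 \boxtimes S_1)^{\oplus 2}, \qquad S_2 \boxtimes S_1 \oplus S_1 \boxtimes S_2, \qquad (S_1 \boxtimes S_2)^{\oplus 2},
\]
the bounds in Theorem \ref{main} (c) are $(2,0)$, $(1,1)$ and $(0,2)$.
We recover the packets $\{\pi_1,\pi_2\}$, $\{\pi_2,\pi_3\}$ and $\{\pi_3,\pi_4\}$.
\end{ex}

\begin{ex}\label{ex.closure}
Let $\sigma = \pi((1/2)^-,(3/2)^+,(5/2)^-)$, a supercuspidal representation of $\SO_{13}(F)$ with reducibility point $7/2$.
Then $\pi = [1/2] \rtimes \sigma$ is irreducible, $\hat\pi = \pi$, and the only non-empty words of $\pi$ are $(1/2)$ and $(-1/2)$.
By Theorem \ref{main}, $\pi \in \Pi_\psi$ if and only if $\lambda_\psi = \lambda_\pi$ and both $1/2$ and $-1/2$ occur among the $B_i$.
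In particular, $\pi \notin \Pi_\psi$ for
\[
\psi = (S_2 \boxtimes S_1)^{\oplus 2} \oplus S_1 \boxtimes S_4 \oplus S_6 \boxtimes S_1.
\]
On the other hand, $\phi_\pi = \phi_{\hat\pi} = [1/2] \oplus [-1/2] \oplus S_2 \oplus S_4 \oplus S_6$.
Breaking $S_4$ into $[3/2] \oplus S_2 \oplus [-3/2]$ gives $\phi_\psi$, and breaking $S_2$ and $S_6$ into characters gives $\phi_{\hat\psi}$.
So $\phi_\pi \geq \phi_\psi$ and $\phi_{\hat\pi} \geq \phi_{\hat\psi}$ in the closure ordering.
Thus Theorem \ref{mainL} is false with the closure ordering in place of $\succeq$.
\end{ex}

\end{document}
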